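# Sharp regularity and long time behavior of multidimensional scalar conservation laws with Brownian fluxes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, the regularizing effect of scalar conservation laws with genuinely nonlinear Brownian fluxes. Bounded entropy solutions gain one full derivative. Their total variation at time $t$ is at most of order $t^{-1/2}$ for small $t$, and at almost every time they belong to $W^{1,p}$ for some $p>1$. The fluxes may depend on space, and any deterministic flux may be added. For space homogeneous Brownian fluxes we show that the nonlinearity condition is necessary, and we find the optimal rate of convergence to the mean.

**AMS Class. Numbers:** 35L65, 60H15, 35B65.

## 1. Introduction

### The general setting and results

We study the regularity of the pathwise (stochastic) entropy solutions of

$$du+\operatorname{div}A^0(x,u)\,dt+\sum_{j=1}^m\operatorname{div}A^j(x,u)\circ dB^j=0\quad\text{in }\mathbb T^d\times(0,\infty),\tag{1.1}$$

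where $B$ is an $m$-dimensional Brownian motion and, for $j=0,\dots,m$,

$$A^j\in C^\infty(\mathbb T^d\times\mathbb R;\mathbb R^d)\quad\text{and}\quad \operatorname{div}_xA^j(x,0)=\operatorname{div}_xA^j(x,1)=0.\tag{1.2}$$

Thus $0$ and $1$ are solutions, and we consider solutions with values in $[0,1]$. When the fluxes do not depend on $x$, this covers all bounded solutions after an affine change of the unknown. We call (1.1) *homogeneous* if, in addition, $A^0=0$.

The noise is assumed to be genuinely nonlinear, that is,

$$\sigma^j(x,v):=\partial_v^2A^j(x,v),\ j=1,\dots,m,\ \text{ span }\mathbb R^d\text{ for all }(x,v)\in\mathbb T^d\times[0,1].\tag{1.3}$$

The basic example is $du+\sum_{i=1}^d\partial_{x_i}A_i(u)\circ dB^i=0$ with $A_i''\neq0$. Another is $A^j=u(1-u)\xi^j(x)$, where the vector fields $\xi^j$ span $\mathbb R^d$ at each point.

The theory of (1.1) was developed by Lions, Perthame and Souganidis [11, 12] and Gess and Souganidis [5]. Its regularizing effect has been studied with stochastic averaging lemmas [13, 6, 2], following the deterministic work of Lions, Perthame and Tadmor [14]. These give a fraction of a derivative. For example, for the stochastic Burgers equation they yield $W^{s,1}$ for $s<1/2$.

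This leaves open the optimal regularity of entropy solutions. For the homogeneous equation with $d=m=1$, the answer follows from the work of Gassiat and Gess [4], Hoel, Karlsen, Risebro and Storrøsten [9] and Lions and Souganidis [15]. To our knowledge, no gain of a full derivative was known when $d\ge2$.

The first result provides it. We write $TV(u)=|Du|(\mathbb T^d)$, and $u(t)$ for $u(\cdot,t)$. The notion of solution is recalled in section 2.

**Theorem 1.1.** *Assume (1.2) and (1.3). For each integer $n\ge1$ there exists $C_n$, depending only on $n$ and the fluxes, such that every solution of (1.1) satisfies, for all $t>0$,*

$$\mathbb E\,\big[TV(u(t))^n\big]\le C_n\min(t,1)^{-n/2}.\tag{1.4}$$

No regularity of $u(0)$ is assumed. Deterministic conservation laws have no such effect when $d\ge2$; see Junca [10]. Theorem 1.1 says that an arbitrarily small noise satisfying (1.3) produces it.

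The order of differentiability cannot be improved, since there is in general no such bound in $W^{s,1}$ with $s>1$; see section 5. The next result shows that (1.3) cannot be weakened either.

**Theorem 1.2.** *Assume that (1.1) is homogeneous and that (1.3) fails. Then, for all $t,R>0$,*

$$\sup_{u(0)}\mathbb P\big(TV(u(t))>R\big)=1,$$

*where the supremum is over smooth initial data with values in $[0,1]$.*

We turn to intermittent regularity. Although shocks do form, the noise removes them at almost every time.

**Theorem 1.3.** *Assume (1.2) and (1.3). There exist $p>1$ and $C$, depending only on the fluxes, such that every solution of (1.1) belongs almost surely to $W^{1,p}(\mathbb T^d)$ for almost every $t$, and, for all $T>0$,*

$$\mathbb E\int_0^T\|Du(t)\|_{L^p}^p\,dt\le C(1+T).$$

For the quadratic flux there is an explicit bound, valid for every continuous path.

**Theorem 1.4.** *Let $\zeta\in C([0,\infty);\mathbb R^d)$, let $K(t)$ be the convex hull of $\zeta([0,t])$, and let $u$ be a bounded periodic pathwise entropy solution of $du+\sum_i\partial_{x_i}(u^2/2)\,d\zeta^i=0$. Then, in the sense of distributions,*

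$$(\zeta(t)-y)\cdot Du(t)\le1\quad\text{for all }y\in K(t).$$

*In particular, $\|Du(t)\|_\infty\le1/\operatorname{dist}(\zeta(t),\partial K(t))$. If $\zeta$ is a Brownian motion, then, for each $t>0$, $u(t)$ is almost surely Lipschitz continuous.*

When $d=1$, the endpoints of $K(t)$ are the running minimum and maximum of $\zeta$, and we recover the bound of [4, 15].

Finally, we consider the long time behavior. Convergence to the mean $\bar u=\int u(x,0)\,dx$ was proved in [6], with a slower algebraic rate than the one below.

**Theorem 1.5.** *Assume that (1.1) is homogeneous and that (1.3) holds. There exist $c,C>0$ such that every solution satisfies, for all $t,R>0$,*

$$\mathbb P\big(TV(u(t))>R\big)\le2e^{-ctR^2}\quad\text{and}\quad \mathbb E\|u(t)-\bar u\|_{L^1}\le Ct^{-1/2}.$$

*Both bounds are optimal. The supremum over the initial data of the probability is at least $ce^{-CtR^2}$, and, for $t\ge1$, that of the expectation is at least $ct^{-1/2}$.*

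Our starting point is the idea of Lions and Souganidis [15]. For $du=H(Du)\cdot d\zeta$ they normalize the Hessian by $\sqrt{D^2H}$, so that it solves a Riccati equation which no longer contains $H$. The inverse of the normalized Hessian then moves by the increments of the path, and the two signs of these increments give bounds from both sides.

The gradient of a smooth solution of the homogeneous equation (1.1) has the same structure; see (3.1). The pointwise argument does not carry over to entropy solutions, because the flux normal to a shock need not be convex or concave. We use instead an integrated form of the Riccati equation, in which the two signs enter through the quadratic variation.

To do so we work with two-point functionals. These go back to Kruzhkov's doubling of variables. They were used for regularity in one dimension by Golse and Perthame [8], and together with Itô's formula for uniqueness by Dareiotis and Gess [3]. The proof of Theorem 1.3 ends with Widman's hole-filling iteration [16].

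We do not determine the best $p$ in Theorem 1.3, nor the best fractional exponent when (1.3) fails.

### Organization of the paper

Section 2 recalls the notion of solution and derives a two-point Itô formula. Theorems 1.1 and 1.2 are proved in section 3, Theorems 1.3 and 1.4 in section 4, and Theorem 1.5 in section 5. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$, $m$ and the fluxes.

## 2. Pathwise entropy solutions

Let $\mathbb M=\mathbb T^d\times[0,1]$, with $L^2$-pairing $\langle\cdot,\cdot\rangle$, and set

$$a^j=\partial_vA^j,\quad b^j=-\operatorname{div}_xA^j,\quad L_j=a^j\cdot D_x+b^j\partial_v,\quad L=L_0+\tfrac12\sum_{j=1}^mL_j^2 .$$

The fields $(a^j,b^j)$ are divergence free and, by (1.2), tangent to $\partial\mathbb M$. Hence $\int_{\mathbb M}L_j\phi=0$ for all $\phi\in C^1(\mathbb M)$. The kinetic function of $u$ is $\chi(x,v,t)=\mathbf 1_{\{v<u(x,t)\}}$, and we write $\bar\chi=1-\chi$.

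**Definition 2.1.** A *solution* of (1.1) is an adapted process $u\in C([0,\infty);L^1(\mathbb T^d))$, with values in $[0,1]$, for which there exists a random nonnegative Radon measure $\mathfrak m$ on $\mathbb M\times[0,\infty)$ such that, for every $\phi\in C^2(\mathbb M)$, almost surely and for all $t$,$$\langle\chi(t),\phi\rangle=\langle\chi(0),\phi\rangle+\sum_{j=1}^m\int_0^t\langle\chi,L_j\phi\rangle\,dB^j+\int_0^t\langle\chi,L\phi\rangle\,ds-\int_{\mathbb M\times[0,t]}\partial_v\phi\,d\mathfrak m.\tag{2.1}$$

This is the Itô form of the kinetic formulation. The pathwise solutions of [11, 12, 5] are defined with test functions transported by the stochastic flow $\Phi_{s,t}$ of the fields $(a^j,b^j)$, that is, by

$$\langle\chi(t),\phi\rangle-\langle\chi(s),\phi\circ\Phi_{s,t}\rangle=-\int_{\mathbb M\times(s,t]}\partial_v(\phi\circ\Phi_{\tau,t})\,d\mathfrak m(x,v,\tau).$$

To obtain (2.1), sum this identity over a partition, expand $\phi\circ\Phi_{s,t}$ by Itô's formula, and let the mesh tend to zero.

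Theorems 1.1 and 1.3 use only Definition 2.1. The definition is invariant under time shifts. A solution started at time $s$ also remains a solution after conditioning on an event of $\mathcal F_s$.

For the other theorems we use the following facts from [11, 5, 6].

**Proposition 2.2.** *Let (1.1) be homogeneous, with $B$ replaced by a continuous path $\zeta$. For each bounded periodic initial datum there is a unique pathwise entropy solution. It is the Kruzhkov solution when $\zeta$ is smooth, and $u(t)$ depends continuously in $L^1$ on $\zeta\in C([0,t];\mathbb R^m)$. The solution operator is an order preserving $L^1$-contraction which commutes with translations and preserves the mean. In particular, $t\mapsto TV(u(t))$ is nonincreasing.*

For $\mathcal K\in C^2(\mathbb M\times\mathbb M)$, let

$$\mathcal Y[\mathcal K]=\iint\mathcal K(x,w,y,v)\,\chi(x,w,t)\,\bar\chi(y,v,t)\,dx\,dw\,dy\,dv .$$

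Let $\mathbf L_j$ be the sum of $L_j$ acting on $(x,w)$ and $L_j$ acting on $(y,v)$, and set $\mathbf L=\mathbf L_0+\frac12\sum_{j\ge1}\mathbf L_j^2$.

**Lemma 2.3.** *Assume that, for all $x,y\in\mathbb T^d$ and $v,w,s\in[0,1]$,*

$$\partial_w\int_s^1\mathcal K(x,w,y,v')\,dv'\ge0\quad\text{and}\quad\partial_v\int_0^s\mathcal K(x,w',y,v)\,dw'\le0.\tag{2.2}$$

*Then there is a continuous nondecreasing process $\mathcal R$ such that*

$$d\mathcal Y[\mathcal K]=\sum_{j=1}^m\mathcal Y[\mathbf L_j\mathcal K]\,dB^j+\mathcal Y[\mathbf L\mathcal K]\,dt-d\mathcal R.$$

*Proof.* Taking $\phi=v$ in (2.1) shows that $\mathfrak m$ has no atoms in time. Since $\int L_j\phi=\int L\phi=0$, the function $\bar\chi$ satisfies (2.1) with $-\mathfrak m$ in place of $\mathfrak m$.

If $\mathcal K$ is a tensor product, Itô's product rule gives the formula, with

$$\mathcal R(t)=\int_{\mathbb M\times[0,t]}\Big(\int\partial_w\mathcal K\,\bar\chi\,dy\,dv\Big)d\mathfrak m(x,w,s)-\int_{\mathbb M\times[0,t]}\Big(\int\partial_v\mathcal K\,\chi\,dx\,dw\Big)d\mathfrak m(y,v,s).$$

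Sums of tensor products are dense in $C^2$, so the formula holds for every $\mathcal K$. The inner integrals are over $v\in[u(y,s),1]$ and $w\in[0,u(x,s)]$ respectively. Hence (2.2) makes $\mathcal R$ nondecreasing. ∎

## 3. The regularizing effect

We begin with a formal computation. If $u$ is a smooth solution of the homogeneous equation, then, along the characteristics, the vector $\mathcal W=(\sigma^j(u)\cdot Du)_{j=1}^m$ satisfies

$$d\mathcal W=-\mathcal W\sum_{j=1}^m\mathcal W^j\circ dB^j.\tag{3.1}$$

Thus the direction of $\mathcal W$ is constant and $1/|\mathcal W|$ is a standard Brownian motion, whatever the fluxes.

We construct below pairs $Y_j^\pm$ of approximations of the total variation, which differ from each other by a bounded amount and can only be lowered by entropy dissipation. Because of (3.1), their differences have martingale parts proportional to $TV(u)$. A bounded process can sustain such fluctuations only if dissipation compensates for them, and this forces the total variation down.

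### The modulus of continuity

Fix a smooth radial probability density $\rho$, supported in the unit ball and positive on $\{|z|\le1/2\}$. Omitting the time variable, set

$$F(\ell)=\int\rho(z)\int_{\mathbb T^d}\big(u(y+\ell z)-u(y)\big)_+\,dy\,dz\quad\text{and}\quad G(\ell)=\frac{F(\ell)}\ell .$$

For a bounded function $h(y,v,z)$ which vanishes for $|z|>1$, let

$$I_0[h]=\frac1\ell\int h(y,v,z)\,\mathbf 1_{\{u(y)\le v<u(y+\ell z)\}}\,dy\,dv\,dz.$$

**Lemma 3.1.** *We have $0\le F\le1$, $F(0^+)=0$, and*

$$I_0[\rho]=G,\qquad I_0[\operatorname{div}(z\rho)]=-F',\qquad |I_0[h]|\le C\|h\|_\infty G.$$

*Moreover, $G(\ell)\le TV(u)\le C\liminf_{\ell\to0}G(\ell)$.*

*Proof.* Let $f(\xi)=\frac12\|u(\cdot+\xi)-u\|_{L^1}$, so that $F(\ell)=\int\ell^{-d}\rho(\xi/\ell)f(\xi)\,d\xi$. This gives the properties of $F$, the two identities and $G\le TV(u)$.

The function $f$ is even and subadditive. Hence, for $|z|\le1$,

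$$f(\ell z)\le4f\big(\ell(z/4+z')\big)+4f(\ell z').$$

Averaging over $|z'|\le1/4$ yields $f(\ell z)\le CF(\ell)$. This implies the bound on $I_0[h]$. It also gives $\|D(u*\rho_\ell)\|_{L^1}\le CG(\ell)$, where $\rho_\ell=\ell^{-d}\rho(\cdot/\ell)$, and the last claim follows. ∎

### The functionals

In view of (1.3), the vectors $\beta^j=(\sum_{i=1}^m\sigma^i\otimes\sigma^i)^{-1}\sigma^j$ are smooth on $\mathbb M$, and

$$\sum_{j=1}^m\sigma^j\otimes\beta^j=\mathrm{Id}.\tag{3.2}$$

Let $\Lambda=1+\max_j(\|\beta^j\|_\infty+\|\partial_v^2\beta^j\|_\infty)$ and

$$\psi_j^\pm(y,v,z)=\pm\beta^j(y,v)\cdot z+\Lambda(2-v^2).$$

For $(y,v)\in\mathbb M$ and $|z|\le1$, these functions are concave in $v$ and take values in $[1,3\Lambda]$. Fix $\ell_0\le1/4$ such that $\ell_0|\partial_v\psi_j^\pm|\le1/2$ there, and a smooth probability density $\varphi$ supported in $[0,1]$.

We use two parameters, a slope $\lambda\ge1$ and a length $\ell\in(0,\ell_0/\lambda]$. *No constant below depends on either of them.* We change variables to

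$$x=y+\ell z,\qquad w=v+\lambda\ell r.$$

Let $U=\{(z,r):|z|\le1,\ 1\le r\le3\Lambda+1\}$. For a bounded function $k(y,v,z,r)$ which vanishes when $(z,r)\notin U$, set

$$I[k]=\frac1\ell\int k(y,v,z,r)\,\mathbf 1_{\{u(y)\le v,\ v+\lambda\ell r<u(y+\ell z)\}}\,dy\,dv\,dz\,dr.$$

Then $I[k]=\mathcal Y[\mathcal K]$, where $\mathcal K=\lambda^{-1}\ell^{-d-2}k$.

The indicator function in $I$ is at most the one in $I_0$. For fixed $(y,z,r)$, the two differ only for $v$ in an interval of length at most $\lambda\ell r$. Therefore

$$|I[k]|\le C\|k\|_\infty G\quad\text{and}\quad\Big|I[k]-I_0\Big[\int k\,dr\Big]\Big|\le C\lambda\|k\|_\infty.\tag{3.3}$$

We define

$$\bar k_j^\pm=\rho(z)\,\varphi(r-\psi_j^\pm),\qquad k_j^\pm=\bar k_j^\pm\,(1+\lambda\ell\,\partial_v\psi_j^\pm),\qquad Y_j^\pm=I[k_j^\pm]\ge0.$$

**Lemma 3.2.** *Let $k=k_j^\pm$. There is a nondecreasing process $\mathcal R_j^\pm$ such that*

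$$dY_j^\pm=\sum_{i=1}^mI[\mathbf L_ik]\,dB^i+I[\mathbf Lk]\,dt-d\mathcal R_j^\pm .$$

*Moreover, $\|\mathbf L_ik\|_\infty\le C\lambda$ and $\|\mathbf Lk\|_\infty\le C\lambda^2$.*

*Proof.* We check (2.2). Fix $x$ and $y$, and let $g(v)=v+\lambda\ell\psi_j^\pm(y,v,z)$. On $[0,1]$, the function $g$ is increasing and concave, and $g(v)>v$. Up to a nonnegative factor independent of $(w,v)$,

$$\mathcal K=\varphi\Big(\frac{w-g(v)}{\lambda\ell}\Big)g'(v).$$

Since $w\le1<g(1)$,

$$\partial_w\int_s^1\mathcal K\,dv=\varphi\Big(\frac{w-g(s)}{\lambda\ell}\Big)\ge0 .$$

Since $g(v)>0$,

$$\int_0^s\mathcal K\,dw=\lambda\ell\,g'(v)\int_{-\infty}^{(s-g(v))/(\lambda\ell)}\varphi .$$

The right side is a product of nonnegative nonincreasing functions of $v$. Hence Lemma 2.3 applies.

In the variables $(y,v,z,r)$, and with $L_i$ acting on $(y,v)$,

$$\mathbf L_i=L_i+\frac{a^i(x,w)-a^i(y,v)}{\ell}\cdot D_z+\frac{b^i(x,w)-b^i(y,v)}{\lambda\ell}\,\partial_r.\tag{3.4}$$

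On $\mathbb M\times U$, these coefficients are bounded in $C^1$ by $C\lambda$, while $k$ is bounded in $C^2$ by $C$. The two bounds follow. ∎

Let $W_j=Y_j^+-Y_j^-$, and let $N_j=I[\mathbf L_j(k_j^+-k_j^-)]$ be the coefficient of $dB^j$ in $dW_j$. The next lemma is the integrated form of (3.1).

**Lemma 3.3.** *We have*

$$|Y_j^\pm-G|\le C\lambda\quad\text{and}\quad\Big|\sum_{j=1}^mN_j+2\lambda F'(\ell)\Big|\le C\lambda^2.$$

*Proof.* Since $\int k_j^\pm\,dr=\rho+O(\lambda\ell)$ and $\ell G\le1$, the first claim follows from (3.3) and Lemma 3.1.

Taylor's formula in (3.4) gives

$$\mathbf L_jk_j^\pm=\bar{\mathbf L}_j\bar k_j^\pm+O(\lambda^2\ell),\tag{3.5}$$

where, with all coefficients evaluated at $(y,v)$,

$$\bar{\mathbf L}_j=L_j+\big(\lambda r\sigma^j+(D_xa^j)z\big)\cdot D_z+\big(r\,\partial_vb^j+\lambda^{-1}D_xb^j\cdot z\big)\partial_r .$$

The function $\hat k_j=\bar k_j^+-\bar k_j^-$ satisfies

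$$\int\hat k_j\,dr=0\quad\text{and}\quad\int r\,\hat k_j\,dr=2\rho(z)\,\beta^j\cdot z.$$

The first identity shows that all terms of $\bar{\mathbf L}_j\hat k_j$, except $\lambda r\sigma^j\cdot D_z\hat k_j$, have zero integral in $r$. The second identity and (3.2) then yield

$$\sum_{j=1}^m\int\bar{\mathbf L}_j\hat k_j\,dr=2\lambda\sum_{j=1}^m\sigma^j\cdot D_z(\rho\,\beta^j\cdot z)=2\lambda\operatorname{div}(z\rho).\tag{3.6}$$

The remainder in (3.5) contributes at most $C\lambda^2\ell G\le C\lambda^2$ to $N_j$. The second claim now follows from (3.3), (3.6) and Lemma 3.1. ∎

**The proof of Theorem 1.1.** After a time shift, it suffices to prove (1.4) at a time $T\in(0,1]$. We take $\lambda=T^{-1/2}$ and allow the constants to depend on $n$.

By Lemma 3.3, $|W_j|\le C_1\lambda$. Let

$$Z=\sum_{j=1}^m\Big(Y_j^++Y_j^--\frac{W_j^2}{2C_1\lambda}\Big)+C_2\lambda,$$

where $C_2$ is so large that $G+\lambda\le Z\le C(G+\lambda)$.

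The derivatives of $Z$ with respect to $Y_j^\pm$ are $1\mp W_j/(C_1\lambda)\in[0,2]$. Hence the terms $d\mathcal R_j^\pm$ can only decrease $Z$. Itô's formula, Lemma 3.2 and (3.3) give

$$dZ\le dM+\Big(C\lambda^2G-\frac1{2C_1\lambda}\sum_jN_j^2\Big)dt,$$

where $M$ is a martingale with $d\langle M\rangle\le C\lambda^2G^2dt$. Lemma 3.3 implies $\sum_jN_j^2\ge c\lambda^2|F'|^2-C\lambda^4$. Therefore

$$dZ\le dM+\big(C\lambda^2Z-c\lambda|F'|^2\big)dt.$$

Since $|F'|\le CG\le CZ$, a second application of Itô's formula yields

$$dZ^n\le nZ^{n-1}dM+\big(C\lambda^2Z^n-c\lambda|F'|^{n+1}\big)dt.\tag{3.7}$$

For fixed $\ell$, the process $Z$ and all the integrands are bounded, so the stochastic integrals have mean zero.

We introduce the norm

$$\|X\|_*=\Big(\mathbb E\,\frac1T\int_0^T\Big|\frac{t\,X(t)}{T\lambda}\Big|^{n+1}dt\Big)^{1/(n+1)},$$

and set $\mathcal N(\ell)=1+\|G(\ell)\|_*$. Multiply (3.7) by $(t/T)^{n+1}$, integrate over $(0,T)$ and take expectations. Using $\lambda^2T=1$ and Hölder's inequality, we obtain

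$$\lambda^{-n}\,\mathbb E\big[G(\ell,T)^n\big]+\|F'(\ell)\|_*^{n+1}\le C\,\mathcal N(\ell)^n\quad\text{for }0<\ell\le\ell_0/\lambda.\tag{3.8}$$

It remains to bound $\mathcal N$. Let $\alpha=n/(n+1)$. Since $G(\ell)\le\ell^{-1}\int_0^\ell|F'|$, Minkowski's inequality and (3.8) give

$$\mathcal N(\ell)\le\frac C\ell\int_0^\ell\mathcal N(s)^\alpha\,ds.$$

Consequently, if $\mathcal N(\ell)\le D\ell^{-a}$ on $(0,\ell_0/\lambda]$ for some $a\in[0,1]$, then $\mathcal N(\ell)\le C'D^\alpha\ell^{-a\alpha}$ on the same interval, where $C'=C/(1-\alpha)$.

We start from the trivial bound $\mathcal N(\ell)\le2/\ell$ and iterate. The exponents tend to $0$ and the constants tend to $(C')^{n+1}$. Thus $\mathcal N\le(C')^{n+1}$.

Returning to (3.8), we find $\mathbb E[G(\ell,T)^n]\le C\lambda^n$ for all small $\ell$. Fatou's lemma and Lemma 3.1 give (1.4). ∎

**The proof of Theorem 1.2.** We use plane waves, as in the deterministic case [10]. For $\mathbf k\in\mathbb Z^d\setminus\{0\}$, let

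$$u(x,0)=U_0(\mathbf k\cdot x),\qquad U_0(s)=v_*+\eta\sin2\pi s,\qquad 0<\eta\le v_*\le1-\eta.\tag{3.9}$$

Suppose that

$$2\pi\eta\sum_{j=1}^m\ \max_{|v-v_*|\le\eta}|\mathbf k\cdot\sigma^j(v)|\ \max_{[0,t]}|B^j|\le\frac12.\tag{3.10}$$

Then the characteristics $s\mapsto s+\sum_j\mathbf k\cdot a^j(U_0(s))B^j$ are diffeomorphisms of the circle up to time $t$, and they define the solution. This is classical for smooth paths, and it follows in general from Proposition 2.2. In particular,

$$TV(u(t))=4\eta|\mathbf k|\quad\text{and}\quad\|u(t)-\bar u\|_{L^1}=2\eta/\pi.\tag{3.11}$$

If (1.3) fails, there exist $v_0\in[0,1]$ and a unit vector $\xi$ such that $\sigma^j(v_0)\cdot\xi=0$ for $j=1,\dots,m$. Take $\eta=R/|\mathbf k|$, and let $|\mathbf k|\to\infty$, $\mathbf k/|\mathbf k|\to\xi$ and $v_*\to v_0$. The probability of (3.10) tends to $1$, and on this event $TV(u(t))=4R$. ∎

## 4. Intermittent regularity

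We now let $\ell\to0$ and use $\lambda$ to isolate the steep part of the solution. For $u\in BV(\mathbb T^d)$, write $Du=\nabla u\,dx+D^su$ and

$$E(\lambda)=|D^su|(\mathbb T^d)+\int_{\{|\nabla u|>\lambda\}}|\nabla u|\,dx.$$

We recall a standard fact about subgraphs; see [7, Section 4.1.5]. The function $\chi=\mathbf 1_{\{v<u(y)\}}$ has finite variation on $\mathbb T^d\times\mathbb R$. The projections of $D\chi$ and $|D\chi|$ on $\mathbb T^d$ are, respectively, the measure $(Du,-dy)$ and its total variation.

Write $D\chi=(\nu_y,\nu_v)|D\chi|$, and set

$$\mu=|\nu_y|\,|D\chi|,\qquad e=\nu_y/|\nu_y|,\qquad q=|\nu_v|/|\nu_y|.$$

Then $\nu_v\le0$ and $E(\lambda)=\mu(\{q<1/\lambda\})$. The variable $q$ is the inverse slope of $u$.

**Lemma 4.1.** *Let $u\in BV(\mathbb T^d)$. Let $k$ be bounded, continuous in $(y,v)$, and zero for $(z,r)\notin U$. If $k_\ell\to k$ uniformly, with the same support condition, then, as $\ell\to0$,*

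$$I[k_\ell]\to J[k]:=\iiint k(y,v,z,r)\,(z\cdot e-\lambda rq)_+\,dz\,dr\,d\mu(y,v),$$

*and $|J[k]|\le C\|k\|_\infty E(\lambda)$. If $\kappa\in(0,1)$ and*

$$E(\lambda/\kappa)>(1-\kappa)E(\lambda),\tag{4.1}$$

*then*

$$\Big|J[k]-\int_{\{q<1/\lambda\}}\iint k\,(z\cdot e)_+\,dz\,dr\,d\mu\Big|\le C\kappa\|k\|_\infty E(\lambda).\tag{4.2}$$

*Proof.* Let $\xi=(z,\lambda r)$. The indicator function in the definition of $I$ equals $(\chi(\cdot+\ell\xi)-\chi)_+$.

The quotients $\ell^{-1}(\chi(\cdot+\ell\xi)-\chi)$ converge weakly to $\xi\cdot D\chi$, and their $L^1$-norms do not exceed the mass of $|\xi\cdot D\chi|$. Hence their positive parts converge weakly to $(\xi\cdot D\chi)_+=(z\cdot e-\lambda rq)_+\,\mu$. Dominated convergence in $(z,r)$ gives the limit.

On $U$, the factor $(z\cdot e-\lambda rq)_+$ vanishes when $q\ge1/\lambda$, which gives the bound on $J[k]$. It differs from $(z\cdot e)_+$ by at most $C\kappa$ when $q<\kappa/\lambda$. Under (4.1), the remaining set $\{\kappa/\lambda\le q<1/\lambda\}$ has measure at most $\kappa E(\lambda)$. This proves (4.2). ∎

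**The proof of Theorem 1.3.** Fix $\tau\in(0,1]$ and $\lambda\ge\tau^{-1/2}$. Let $\kappa\in(0,1/2)$ be a small constant, to be chosen; until then, the constants do not depend on it. By Theorem 1.1, $\mathbb E\,TV(u(t))\le C\tau^{-1/2}$ for $t\in[\tau,2\tau]$.

Let $\mathcal B\subset\Omega\times(\tau,2\tau)$ be the set where (4.1) holds for $u(t)$. The aim is to show that $\mathcal B$ carries at most half of the expected integral of $E(\lambda)$, up to a small error.

Let $S_j=Y_j^++Y_j^-+\ell$, let $P_j$ be the coefficient of $dB^j$ in $dS_j$, and set

$$\Gamma=\sum_{j=1}^m\Big(2S_j-\sqrt{W_j^2+\kappa^2S_j^2}\Big).$$

As a function of the variables $Y_j^\pm$, $\Gamma$ is smooth and concave, and its partial derivatives lie in $[0,4]$. Also, $0\le\Gamma\le C(TV(u)+\ell)$.

We apply Itô's formula and Lemma 3.2. In the quadratic variation of the $j$-th summand we keep only the contribution of $B^j$. This gives

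$$\mathbb E\int_\tau^{2\tau}Q\,dt\le\mathbb E\,\Gamma(\tau)+C\lambda^2\,\mathbb E\int_\tau^{2\tau}I[\mathbf 1_U]\,dt,\tag{4.3}$$

where

$$Q=\sum_{j=1}^m\frac{\kappa^2(S_jN_j-W_jP_j)^2}{2(W_j^2+\kappa^2S_j^2)^{3/2}}.$$

Next we let $\ell\to0$. Write $E=E(\lambda)$ and $c_0=\int\rho(z)(z\cdot e)_+\,dz>0$, which does not depend on the unit vector $e$. An integration by parts gives $\int\operatorname{div}(z\rho)(z\cdot e)_+\,dz=-c_0$.

By Lemma 4.1, (3.5) and (3.6), on $\mathcal B$ we have

$$\lim Y_j^\pm=(c_0+O(\kappa))E,\qquad\sum_j\lim N_j=-2\lambda(c_0+O(\kappa))E,\qquad|\lim P_j|\le C\lambda E.$$

In particular, $|\lim W_j|\le C\kappa E$ for all $j$, and $|\lim N_j|\ge c\lambda E$ for at least one $j$ if $\kappa$ is small. For this $j$, the numerator in $Q$ is eventually at least $c\kappa^2\lambda^2E^4$, and the denominator is at most $C\kappa^3E^3$. Hence

$$\liminf_{\ell\to0}Q\ge\frac{c\lambda^2}\kappa\,E\,\mathbf 1_{\mathcal B}.$$

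We use Fatou's lemma on the left side of (4.3). On the right side we use dominated convergence, since $I[\mathbf 1_U]\le C\,TV(u)$. With $\mathcal E(\lambda)=\mathbb E\int_\tau^{2\tau}E(\lambda)\,dt$, we obtain

$$\mathbb E\int_\tau^{2\tau}E(\lambda)\mathbf 1_{\mathcal B}\,dt\le C\kappa\,\mathcal E(\lambda)+C\lambda^{-2}\tau^{-1/2}.$$

We now fix $\kappa$ so that also $C\kappa\le1/2$. Outside $\mathcal B$ we have $E(\lambda/\kappa)\le(1-\kappa)E(\lambda)$, while $E(\lambda/\kappa)\le E(\lambda)$ everywhere. Therefore

$$\mathcal E(\lambda/\kappa)\le(1-\kappa/2)\,\mathcal E(\lambda)+C\lambda^{-2}\tau^{-1/2}.$$

Theorem 1.1 gives $\mathcal E(\lambda)\le C\tau^{1/2}$ for all $\lambda>0$. Define $\gamma\in(0,1)$ by $\kappa^{2\gamma}=1-\kappa/2$. Iterating from $\lambda=\tau^{-1/2}$, we find

$$\mathcal E(\lambda)\le C\tau^{1/2}\min\big(1,(\lambda\sqrt\tau)^{-2\gamma}\big).$$

Letting $\lambda\to\infty$ shows that $D^su(t)=0$ almost everywhere in $\Omega\times(\tau,2\tau)$. Moreover, with $p=1+\gamma$,

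$$\mathbb E\int_\tau^{2\tau}\|Du(t)\|_{L^p}^p\,dt=\gamma\int_0^\infty\lambda^{\gamma-1}\mathcal E(\lambda)\,d\lambda\le C\tau^{(1-\gamma)/2}.$$

Summing over dyadic $\tau$ gives the claim on $(0,1)$, and time shifts give it on $(0,T)$. ∎

**The proof of Theorem 1.4.** As in Bénilan and Crandall [1], we combine an invariance of the equation with the comparison principle. By Proposition 2.2, we may assume that $\zeta$ is smooth when proving the first claim.

Fix $s\ge0$ and $h>0$. The function

$$u^h(x,t)=u\big(x-h(\zeta(t)-\zeta(s)),t\big)+h$$

is an entropy solution of the same equation, and $u^h(s)\ge u(s)$. Hence $u^h(t)\ge u(t)$ for $t\ge s$. Dividing by $h$ and letting $h\to0$ gives $(\zeta(t)-\zeta(s))\cdot Du(t)\le1$.

Convex combinations extend this inequality to all $y\in K(t)$. If $K(t)$ contains the ball of radius $\delta$ centered at $\zeta(t)$, it follows that $\|Du(t)\|_\infty\le1/\delta$.

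If $\zeta$ is a Brownian motion, then so is $s\mapsto\zeta(t-s)-\zeta(t)$. By Blumenthal's zero-one law, this process almost surely visits each of the $2^d$ open orthants. Thus $\zeta(t)$ is an interior point of $K(t)$. ∎

## 5. The long time behavior

In this section (1.1) is homogeneous and (1.3) holds.

**The proof of Theorem 1.5.** For $N\in\mathbb N$, the function $\tilde u(x,t)=u(Nx,N^2t)$ solves (1.1) with the Brownian motion $N^{-1}B(N^2t)$. Also, $TV(\tilde u(t/N^2))=N\,TV(u(t))$. Choosing $N^2\ge t$ and applying Theorem 1.1 to $\tilde u$, we get

$$\mathbb E\,TV(u(t))\le C_0t^{-1/2}\quad\text{for all }t>0.$$

Poincaré's inequality gives the bound on $\mathbb E\|u(t)-\bar u\|_{L^1}$.

The constant $C_0$ does not depend on the initial datum. Hence, for $\tau=(2C_0/R)^2$ and all $s\ge0$,

$$\mathbb P\big(TV(u(s+\tau))>R\,\big|\,\mathcal F_s\big)\le\tfrac12 .$$

Since $TV(u(\cdot))$ is nonincreasing, it follows that $\mathbb P(TV(u(t))>R)\le2^{-\lfloor t/\tau\rfloor}$. This is the first bound.

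For the optimality, we use (3.9) with $v_*=1/2$, $\mathbf k=(N,0,\dots,0)$ and $\eta=R/N\le1/2$. Condition (3.10) holds on the event $\{\max_{[0,t]}|B|\le c/R\}$, whose probability is at least $ce^{-CtR^2}$. By (3.11), $TV(u(t))=4R$ on this event.

Finally, for $t\ge1$, take $N=1$ and $R=t^{-1/2}/2$. Then (3.11) gives $\mathbb E\|u(t)-\bar u\|_{L^1}\ge ct^{-1/2}$. ∎

We conclude with the claim made after Theorem 1.1. Take $R=1$ in the last example. On an event of positive probability which does not depend on $N$, the solution $u(t)$ has period $1/N$ and total variation $4$. The fractional Poincaré inequality on a period then gives $\|u(t)\|_{W^{s,1}}\ge c_sN^{s-1}$ for $1<s<2$. Since $N$ is arbitrary, one derivative is the largest possible gain.

## References

1. P. Bénilan and M. G. Crandall, Regularizing effects of homogeneous evolution equations, in *Contributions to Analysis and Geometry*, Johns Hopkins Univ. Press, 1981.
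2. K. Chouk and B. Gess, Path-by-path regularization by noise for scalar conservation laws, *J. Funct. Anal.* 277 (2019).
3. K. Dareiotis and B. Gess, Nonlinear diffusion equations with nonlinear gradient noise, *Electron. J. Probab.* 25 (2020).
4. P. Gassiat and B. Gess, Regularization by noise for stochastic Hamilton–Jacobi equations, *Probab. Theory Related Fields* 173 (2019).
5. B. Gess and P. E. Souganidis, Scalar conservation laws with multiple rough fluxes, *Commun. Math. Sci.* 13 (2015).
6. B. Gess and P. E. Souganidis, Long-time behavior, invariant measures, and regularizing effects for stochastic scalar conservation laws, *Comm. Pure Appl. Math.* 70 (2017).
7. M. Giaquinta, G. Modica and J. Souček, *Cartesian Currents in the Calculus of Variations I*, Springer, 1998.
8. F. Golse and B. Perthame, Optimal regularizing effect for scalar conservation laws, *Rev. Mat. Iberoam.* 29 (2013).
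9. H. Hoel, K. H. Karlsen, N. H. Risebro and E. B. Storrøsten, Path-dependent convex conservation laws, *J. Differential Equations* 265 (2018).
10. S. Junca, High frequency waves and the maximal smoothing effect for nonlinear scalar conservation laws, *SIAM J. Math. Anal.* 46 (2014).
11. P.-L. Lions, B. Perthame and P. E. Souganidis, Scalar conservation laws with rough (stochastic) fluxes, *Stoch. Partial Differ. Equ. Anal. Comput.* 1 (2013).
12. P.-L. Lions, B. Perthame and P. E. Souganidis, Scalar conservation laws with rough (stochastic) fluxes: the spatially dependent case, *Stoch. Partial Differ. Equ. Anal. Comput.* 2 (2014).
13. P.-L. Lions, B. Perthame and P. E. Souganidis, Stochastic averaging lemmas for kinetic equations, *Séminaire Laurent Schwartz, EDP et applications*, 2011–2012.
14. P.-L. Lions, B. Perthame and E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, *J. Amer. Math. Soc.* 7 (1994).
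15. P.-L. Lions and P. E. Souganidis, New regularity results and long time behavior of pathwise (stochastic) Hamilton–Jacobi equations, *Res. Math. Sci.* 7 (2020).
16. K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971).
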